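\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbf{D}^{\sigma}}
\newcommand{\Z}{\mathcal{C}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Nirenberg's theorem for nonlocal Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the plane, viscosity solutions of every uniformly elliptic Isaacs equation built from symmetric stable operators of order $\sigma\in[1,2)$ are $C^{\sigma+\alpha}$ when the data are H\"older continuous. The operator need not be concave, differentiable, or close to the fractional Laplacian. The spectral measures may be singular, and the estimate is uniform as $\sigma\to2$. The result fails in dimension eight for every $\sigma\in(1,2)$, and in dimension five for $\sigma$ near $2$.
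\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regularity theory of nonlocal Isaacs equations, which govern zero-sum games driven by jump processes, goes back to Caffarelli and Silvestre \cite{CS1}. For symmetric $\sigma$-stable processes these equations read
\begin{equation}\label{eq}
I(u,x):=\inf_a\sup_b\Big\{(2-\sigma)\int_{\Sp^{n-1}}\int_0^\infty\delta u(x,t\theta)\frac{dt}{t^{1+\sigma}}\,\nu^x_{ab}(d\theta)+c_{ab}(x)\Big\}=0,
\end{equation}
where $\delta u(x,y)=u(x+y)+u(x-y)-2u(x)$. Uniform ellipticity means that each spectral measure $\nu=\nu^x_{ab}$ is even, nonnegative, and satisfies
\begin{equation}\label{ell}
\nu(\Sp^{n-1})\le\Lambda,\qquad\int\langle\theta,e\rangle^2\,\nu(d\theta)\ge\lambda>0\quad\text{for all }e\in\Sp^{n-1}.
\end{equation}
Up to the value of $\lambda$, this is the general class of stable operators of \cite{RS1}. Equations \eqref{eq} whose spectral measures have densities bounded above and below are the subject of \cite{RS2}. The book \cite{FR} surveys the field.

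For translation invariant operators with kernels comparable to that of the fractional Laplacian, solutions are $C^{1,\alpha}$ for a small $\alpha$. This is proved in \cite{CS1} for regular kernels, and by Kriventsov \cite{Kri} for rough kernels and $\sigma>1$. It makes solutions classical only when $\sigma<1+\alpha$. For larger $\sigma$, the available $C^{\sigma+\alpha}$ estimates assume concavity, as in Caffarelli--Silvestre \cite{CS3}, Serra \cite{Ser} and Jin--Xiong \cite{JX}, or are perturbative. For singular kernels, Fern\'andez-Real and Ros-Oton \cite{FR2} proved Schauder and Cordes--Nirenberg estimates for linear equations whose coefficients are H\"older continuous or have small oscillation.

The second order theory has one more general source of classical solutions. Nirenberg \cite{N} proved in 1953 that in two dimensions solutions of $F(D^2u)=0$ are $C^{2,\alpha}$ for every uniformly elliptic $F$. Nadirashvili, Tkachev and Vl\u adu\c t \cite{NV1,NTV,NV2} showed that this fails from dimension five on. To our knowledge, the literature leaves open whether Nirenberg's theorem holds for \eqref{eq}, even for smooth positive kernels.

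The obstacle is that the classical proof is a piece of $2\times2$ linear algebra. If $w$ solves a linear uniformly elliptic equation, then $|D^2w|^2\le-C\det D^2w$, and the determinant is a divergence. In contrast, the stable operators of a given order $\sigma<2$ span an infinite dimensional space, already in the plane.

We show that the theorem holds nonetheless. Below, $\Z^s$ is the H\"older--Zygmund space, which is $C^s$ when $s$ is not an integer.

\begin{thm}\label{main}
There is an absolute constant $c_*>0$ with the following property. Let $n=2$, $1\le\sigma<2$ and $0<\alpha<\overline\alpha:=c_*\lambda/\Lambda$. Assume \eqref{ell} and, for all $a,b$ and $x,y\in B_1$,
$$|I(0,x)|\le M,\quad|c_{ab}(x)-c_{ab}(y)|\le M|x-y|^\alpha,\quad\|\nu^x_{ab}-\nu^y_{ab}\|_{TV}\le A|x-y|^\alpha.$$
Then every viscosity solution $u\in C^\alpha(\R^2)$ of \eqref{eq} in $B_1$ is a classical solution in $B_{1/2}$, and
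$$\|u\|_{\Z^{\sigma+\alpha}(B_{1/2})}\le C\big(M+\|u\|_{C^\alpha(\R^2)}\big),$$
where $C$ depends only on $\lambda$, $\Lambda$, $\alpha$ and $A$.
\end{thm}

\begin{rem}
Neither $\overline\alpha$ nor $C$ depends on $\sigma$. As $\sigma\to2$, the operator with spectral measure $\nu$ tends to the second order operator with coefficient matrix $\int\theta\otimes\theta\,d\nu$. Every positive definite matrix has this form, so the limit covers the full range of Nirenberg's theorem.
\end{rem}

\begin{rem}
For rough kernels, a global H\"older norm on the right is needed even for linear equations \cite{Ser,RS1}. For H\"older continuous positive kernels, boundedness of $u$ is enough; see Section 7.
\end{rem}

A restriction on the dimension is necessary at every order above one.

\begin{thm}\label{sing}
Suppose that either
\begin{enumerate}
\item[(a)] $n=8$ and $1<\beta<\sigma<2$, or
\item[(b)] $n=5$, $\beta=3/2$, and $\sigma<2$ is sufficiently close to $2$.
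\end{enumerate}
Then there is a translation invariant equation \eqref{eq} with $I(0)=0$ that has a nonzero viscosity solution in $\R^n$ which is homogeneous of degree $\beta$, and hence not $C^\sigma$ near the origin. The equation involves only finitely many spectral measures, each with a smooth positive density.
\end{thm}

\begin{rem}
We do not decide the remaining cases with $3\le n\le7$, and we make no claim about kernels that are not homogeneous. The $L^p$ estimate behind Theorem \ref{main} fails for such kernels, even with continuous coefficients; see \cite{Ryu,DJK} and the references there.
\end{rem}

Our starting point is the work of Yu \cite{Yu}. He writes a nonlocal equation as a pointwise relation for a Hessian of order $\sigma$, whose simplest form is the matrix
$$D^\sigma u(x)=(2-\sigma)\int\delta u(x,y)\frac{y\otimes y}{|y|^{n+\sigma+2}}\,dy,$$
also used by Guillen and Schwab \cite{GS}. Since this Hessian is as regular as $\Delta^{\sigma/2}u$, he can argue as for second order equations, with difference quotients and cut-offs. In this way he proves smoothness for smooth concave operators, starting from Serra's estimate.

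The matrix $D^\sigma u$ sees only a small part of the class \eqref{ell}. For example, the symbol of $\tr(QD^\sigma u)$ with $Q\ge0$ varies on the unit sphere by a factor of at most $1+\sigma$. We therefore use as Hessian the whole family of directional derivatives of order $\sigma$, which is a function on the circle. Yu's matrix consists of its lowest Fourier modes. Every mode is a power of the Beurling transform applied to $\Delta^{\sigma/2}u$, and the weights of the nonzero modes add up to exactly the weight of the zero mode. Ellipticity gives a strict gain in the modes that form the traceless part of $D^\sigma u$. This yields an $L^p$ estimate that needs no regularity of the coefficients. Its use follows the ideas of Cordes, Talenti and Campanato (see \cite{MPS}), and the passage to $p>2$ follows Bojarski (see \cite{AIM}).

Section 2 defines the Hessian and collects its properties. Section 3 proves the $L^p$ estimate. Section 4 applies it to increments and obtains an a priori $C^{\sigma+\alpha}$ estimate, which Section 5 transfers to viscosity solutions. Section 6 proves Theorem \ref{sing}, and Section 7 gives two applications.

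\section{Preliminaries}

Let $\HH$ be the space of even continuous functions on $\Sp^{n-1}$, with the maximum norm $|h|$.

\begin{defi}
The \emph{directional Hessian} of order $\sigma$ of $u$ at $x$ is the function
$$\D u(x)(\theta)=(2-\sigma)\int_0^\infty\delta u(x,t\theta)\frac{dt}{t^{1+\sigma}},\qquad\theta\in\Sp^{n-1}.$$
\end{defi}

Thus $D^\sigma u(x)=\int\D u(x)(\theta)\,\theta\otimes\theta\,d\theta$. Equation \eqref{eq} becomes $F(\D u(x),x)=0$, where
$$F(h,x)=\inf_a\sup_b\Big\{\int h\,d\nu^x_{ab}+c_{ab}(x)\Big\}.$$
The measures satisfying \eqref{ell} form a convex, weakly compact set. Hence, given $h,h'\in\HH$ and $x$, there is one of them with
\begin{equation}\label{F1}
F(h,x)-F(h',x)=\int(h-h')\,d\nu.
\end{equation}
Under the assumptions of Theorem \ref{main} we also have
\begin{equation}\label{F2}
|F(0,x)|\le M,\qquad|F(h,x)-F(h,y)|\le(M+A|h|)|x-y|^\alpha.
\end{equation}
The proof uses no other property of $F$.

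\begin{defi}
Let $u\in C(\R^n)$ satisfy $|u(x)|\le C(1+|x|)^\beta$ for some $\beta<\sigma$. It is a \emph{viscosity subsolution} in $\Omega$ if the following holds. Whenever $\varphi$ is $C^2$ on a closed ball in $\Omega$ centered at $x$, with $\varphi\ge u$ on the ball and $\varphi(x)=u(x)$, the extension of $\varphi$ by $u$ satisfies $F(\D\varphi(x),x)\ge0$. Supersolutions are defined by reversing both inequalities, and a solution is both.
\end{defi}

From here to the end of Section 5, $n=2$ and $1\le\sigma<2$. Unless stated otherwise, constants may depend on $\lambda,\Lambda,\alpha,A$, but not on $\sigma$. Norms without a domain are taken over $\R^2$, and $[\,\cdot\,]_\gamma$ is the H\"older seminorm.

Fix a radial Schwartz function $\phi$ whose Fourier transform equals $1$ on $B_1$ and is supported in $B_2$. Put $\phi_R=R^{-2}\phi(\cdot/R)$ and $\Delta_jv=(\phi_{2^{-j}}-\phi_{2^{1-j}})*v$ for $j\in\mathbb Z$. The norm of $\Z^s=\Z^s(\R^2)$ is
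$$\|v\|_{\Z^s}=\|v\|_\infty+\sup_{j\ge0}2^{js}\|\Delta_jv\|_\infty,$$
and $\Z^s(B_r)$ is the space of restrictions. The definition gives
\begin{equation}\label{interp}
\|v\|_{\Z^{s-\gamma}}\le C\|v\|_\infty^{\gamma/3}\|v\|_{\Z^s}^{1-\gamma/3}\qquad(0<\gamma<s\le3).
\end{equation}

For fixed $\theta$, the operator $v\mapsto\D v(\cdot)(\theta)$ has symbol $-m_\sigma|\langle\theta,\xi\rangle|^\sigma$, where $m_\sigma$ lies between two positive absolute constants. We denote its mean over $\theta$ by $L_0$. It is a negative multiple of $(-\Delta)^{\sigma/2}$, with a factor that is also bounded above and below.

The next result is the analogue for $\D$ of the mapping property of $D^\sigma$ in \cite[Section 2]{Yu}.

\begin{prop}\label{map}
Let $0<\gamma\le1/2$ and $v\in\Z^{\sigma+\gamma}$. Then
$$\|\D v\|_{C^\gamma}\le C_\gamma\|v\|_{\Z^{\sigma+\gamma}},\qquad\sup_{j\in\mathbb Z}2^{j(\sigma+\gamma)}\|\Delta_jv\|_\infty\le C[\D v]_\gamma.$$
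Moreover, if $f\in C^\gamma(\R^2)$ vanishes within distance $d$ of a set $\Sigma$, then
\begin{equation}\label{tail}
\|\D f\|_{C^\gamma(\Sigma)}\le2d^{-\sigma}\|f\|_{C^\gamma}.
\end{equation}
\end{prop}

\begin{proof}
Splitting the integral at $t=r$ gives
$$\|\D f\|_\infty\le C\big(r^{-\sigma}\|f\|_\infty+r^{2-\sigma}\|D^2f\|_\infty\big).$$
With $r=2^{-j}$ and Bernstein's inequality, we get for $j\ge0$
$$\|\D\Delta_jv\|_\infty+2^{-j}\|\nabla\D\Delta_jv\|_\infty\le C2^{-j\gamma}\|v\|_{\Z^{\sigma+\gamma}}.$$
The term $\phi_2*v$ obeys the bound for $j=0$. Summing gives the first estimate.

Next, $\Delta_jv=2^{-j\sigma}\,2^{2j}k(2^j\cdot)*L_0v$, where $k$ has integral zero and is bounded in the Schwartz class uniformly in $\sigma$. Since $[L_0v]_\gamma\le[\D v]_\gamma$, the second estimate follows.

Finally, \eqref{tail} holds because for $x\in\Sigma$
\[\D f(x)(\theta)=(2-\sigma)\int_{|t|\ge d}f(x+t\theta)\frac{dt}{|t|^{1+\sigma}}.\qedhere\]
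\end{proof}

Cut-offs produce errors of lower order.

\begin{prop}\label{comm}
Let $\eta\in C_c^\infty(\R^2)$, let $v\in\Z^s$ for some $s>\sigma$, and put $E(\eta,v)=\D(\eta v)-\eta\D v$. For $0<\gamma\le1/2$,
$$\|E(\eta,v)\|_{C^\gamma}\le C_\gamma\|\eta\|_{C^3}\|v\|_{\Z^{\sigma-1+2\gamma}}.$$
\end{prop}

\begin{proof}
The value of $E(\eta,v)(x)$ at $\theta$ is
$$v(x)\D\eta(x)(\theta)+(2-\sigma)\int_\R\big(\eta(x+t\theta)-\eta(x)\big)\big(v(x+t\theta)-v(x)\big)\frac{dt}{|t|^{1+\sigma}}.$$
Proposition \ref{map} handles the first term. Let $\tau=\sigma-1+\gamma(2-\sigma)\in(0,1]$. From $\|\Delta_j(v(\cdot+y)-v)\|_\infty\le C(2^j|y|)^\tau\|\Delta_jv\|_\infty$ we obtain
$$\|v(\cdot+y)-v\|_{C^\gamma}\le C_\gamma\min\{1,|y|^\tau\}\|v\|_{\Z^{\tau+\gamma}}.$$
Also $\|\eta(\cdot+y)-\eta\|_{C^\gamma}\le C\min\{1,|y|\}\|\eta\|_{C^2}$. The claim follows, since $(2-\sigma)\int_0^1t^{\tau-\sigma}dt=1/\gamma$ and $\tau+\gamma\le\sigma-1+2\gamma$.
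\end{proof}

Set $\kappa=\lambda/\Lambda$. By \eqref{ell}, $\kappa\le1/2$.

\begin{defi}
Let $\mathcal N$ be the set of even probability measures on $\Sp^1$ with $\int\langle\theta,e\rangle^2d\nu\ge\kappa$ for all $e\in\Sp^1$. The \emph{defect} of $h\in\HH$ is
$$\dd(h)=\min_{\nu\in\mathcal N}\Big|\int h\,d\nu\Big|.$$
\end{defi}

The set $\mathcal N$ contains the uniform probability measure and the normalization of every measure satisfying \eqref{ell}. We will often use that
$$\dd(th)=|t|\,\dd(h),\qquad\dd(h+h')\le\dd(h)+|h'|.$$

\section{$L^p$ estimate}

This is the section where the dimension matters. The estimate comes from the following identity.

\begin{lem}\label{cos}
Write $|\cos t|^\sigma=\sum_{k\in\mathbb Z}\mu_ke^{2ikt}$ and $\omega_k=|\mu_k|/\mu_0=\omega_{-k}$. Then
$$\sum_{k\ne0}\omega_k=1,\qquad\omega_1\ge\frac13,\qquad\omega_k\le\frac1{2k^2}\quad(k\ne0).$$
\end{lem}

\begin{proof}
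The Lipschitz function $y=|\cos t|^\sigma$ satisfies $y'\cos t+\sigma y\sin t=0$ almost everywhere. The coefficient of $e^{i(2k+1)t}$ in this equation gives
$$(2k+2+\sigma)\mu_{k+1}=(\sigma-2k)\mu_k.$$
Hence $\omega_1=\sigma/(\sigma+2)\in[\frac13,\frac12]$, and $\omega_{k+1}\le\frac{2k-1}{2k+3}\omega_k$ for $k\ge1$. It follows that $\omega_k\le\frac3{2(4k^2-1)}\le\frac1{2k^2}$. For $k\ge1$ the recursion can also be written as
$$2\sigma\omega_k=(2k+\sigma)\omega_k-(2k+2+\sigma)\omega_{k+1}.$$
Summing, we find $2\sigma\sum_{k\ge1}\omega_k=(2+\sigma)\omega_1=\sigma$.
\end{proof}

For $h\in\HH$ let $h_k=\frac1{2\pi}\int_0^{2\pi}h(e^{it})e^{-2ikt}dt$, and define
$$\mathcal E(h)=(1-2\kappa)\big(|h_1|+|h_{-1}|\big)+\sum_{|k|\ge2}|h_k|\in[0,\infty].$$
If $\nu\in\mathcal N$, then $\int\cos2(t-s)\,d\nu=1-2\int\sin^2(t-s)\,d\nu\le1-2\kappa$ for every $s$. In other words, $|\int e^{2it}d\nu|\le1-2\kappa$. Expanding $h$ in its Fourier series, we conclude that
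\begin{equation}\label{near}
\Big|\int h\,d\nu-h_0\Big|\le\mathcal E(h)\quad\text{for }\nu\in\mathcal N,\qquad\text{and so}\qquad|h_0|\le\dd(h)+\mathcal E(h).
\end{equation}

Define $p>2$ by
$$1-\frac2p=\overline\alpha=c_*\kappa,$$
where $c_*\le1/4$ is fixed in the next proof. Let $L^{\sigma,p}=\{v\in L^p:L_0v\in L^p\}$ be the Bessel potential space.

\begin{prop}\label{CZ}
The operator $\D$ extends to a bounded map from $L^{\sigma,p}$ to $L^p(\R^2;\HH)$. For $v\in L^{\sigma,p}$,
\begin{gather}
\|\mathcal E(\D v)\|_p\le(1-\kappa)\|L_0v\|_p,\label{contr}\\
\|\D v\|_p\le3\|L_0v\|_p\le\frac3\kappa\|\dd(\D v)\|_p.\label{cz}
\end{gather}
\end{prop}

\begin{proof}
Let $v$ be a Schwartz function and $h=\D v$, so that $h_0=L_0v$. The operator $v\mapsto h_k$ has symbol $-m_\sigma\mu_k|\xi|^\sigma e^{-2ik\arg\xi}$. Therefore
$$|h_k|=\omega_k|\mathcal B^kL_0v|,$$
where $\mathcal B$ is the Beurling transform, with symbol $e^{-2i\arg\xi}$.

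Let $k\neq0$. The operator $\mathcal B^k$ is an isometry of $L^2$. By Mikhlin's theorem its norm on $L^4$ is at most $C_0k^2$, with $C_0\ge1$ absolute. By the Riesz--Thorin theorem, its norm on $L^p$ is at most
$$(C_0k^2)^{2\overline\alpha}\le1+8\overline\alpha\,(C_0k^2)^{1/4},$$
where we used convexity in $\overline\alpha\in[0,1/8]$. Choose $c_*$ so that
$$8c_*\sum_{k\ge1}k^{-2}(C_0k^2)^{1/4}\le\frac13.$$
Lemma \ref{cos} then gives $\sum_{k\ne0}\|h_k\|_p\le(1+\kappa/3)\|L_0v\|_p$ and
$$\|\mathcal E(h)\|_p\le\Big(1-4\kappa\omega_1+\frac\kappa3\Big)\|L_0v\|_p\le(1-\kappa)\|L_0v\|_p.$$
As $|h|\le\sum_k|h_k|$, this proves \eqref{contr} and the first half of \eqref{cz}. Both extend to $L^{\sigma,p}$ by density. The second half of \eqref{cz} follows from \eqref{near} and \eqref{contr}.
\end{proof}

If $v\in L^{\sigma,p}\cap\Z^s$ with $s>\sigma$, mollification shows that the extension agrees with the pointwise definition of $\D v$. We now pass to bounded functions.

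\begin{lem}\label{loc}
Let $v\in\Z^s$ for some $s>\sigma$, and suppose that $\dd(\D v)\le N$ in $\R^2$. Then for every $R>0$,
$$R^{\sigma-2/p}\|\D v\|_{L^p(B_R)}+R^\alpha[v]_\alpha\le C\big(\|v\|_\infty+R^\sigma N\big).$$
\end{lem}

\begin{proof}
By scaling we take $R=1$. Put $s_1=\sigma-2/p=\sigma-1+\overline\alpha$ and $s_0=s_1-\overline\alpha/2$. Given $x_0$, let $\eta$ be a translate of a fixed cut-off, equal to $1$ on $B_1(x_0)$ and supported in $B_2(x_0)$.

Proposition \ref{comm} with $\gamma=\overline\alpha/4$ gives $|E(\eta,v)|\le C\|v\|_{\Z^{s_0}}$. For $|x-x_0|\ge4$ we also have
$$|E(\eta,v)(x)|=|\D(\eta v)(x)|\le C\|v\|_\infty|x-x_0|^{-2}.$$
Thus $\|E(\eta,v)\|_p\le C\|v\|_{\Z^{s_0}}$, and $\eta v\in L^{\sigma,p}$. Since $\dd(\D(\eta v))\le N|\eta|+|E(\eta,v)|$, estimate \eqref{cz} yields
\begin{equation}\label{loc1}
\|\D(\eta v)\|_p\le C\big(N+\|v\|_{\Z^{s_0}}\big).
\end{equation}

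For $j\ge0$, Bernstein's inequality and the decay of $\phi$ give
\begin{align*}
|\Delta_jv(x_0)|&\le\|\Delta_j(\eta v)\|_\infty+|\Delta_j((1-\eta)v)(x_0)|\\
&\le C2^{-js_1}\|L_0(\eta v)\|_p+C2^{-3j}\|v\|_\infty.
\end{align*}
As $x_0$ is arbitrary, $\|v\|_{\Z^{s_1}}\le C(N+\|v\|_{\Z^{s_0}})$. By \eqref{interp} we get $\|v\|_{\Z^{s_1}}\le C(N+\|v\|_\infty)$. This bounds $[v]_\alpha$, because $\alpha<s_1$. The bound on $\D v$ follows from \eqref{loc1} with $x_0=0$, because $\D v=\D(\eta v)-E(\eta,v)$ in $B_1$.
\end{proof}

\section{$C^{\sigma+\alpha}$ estimate}

A fully nonlinear equation controls the defect of the increments of $\D v$. We show that this controls the increments themselves.

\subsection{Estimate in the whole plane}
The idea is to apply Lemma \ref{loc} to an increment of $v$, on a ball much larger than the step.

\begin{prop}\label{glob}
Let $v\in\Z^{\sigma+\alpha}$ and $h=\D v$. Suppose that
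$$\dd(h(x)-h(y))\le N|x-y|^\alpha\qquad\text{for all }x,y\in\R^2.$$
Then $[h]_\alpha\le CN$ and $\|v\|_{\Z^{\sigma+\alpha}}\le C(N+\|v\|_\infty)$.
\end{prop}

\begin{proof}
By Proposition \ref{map}, $Q=[h]_\alpha$ is finite, and the second claim follows from the first. Replacing $v$ by $r^{-\sigma-\alpha}v(x_0+r\,\cdot)$ changes neither $Q$ nor $N$. It therefore suffices to prove
\begin{equation}\label{goal}
|h(z)-h(0)|\le\tfrac12Q+CN\qquad\text{for }|z|=1.
\end{equation}

Let $R\ge1$ be a power of $2$, and put
$$w=v(\cdot+z)-v,\qquad w^1=\phi_R*w,\qquad w^2=w-w^1.$$
Since $\D w^1$ is an increment of $\phi_R*h$,
$$\|\D w^1\|_\infty\le\|\nabla(\phi_R*h)\|_\infty\le CQR^{\alpha-1}.$$
By hypothesis $\dd(\D w)\le N$, so $\dd(\D w^2)\le N+CQR^{\alpha-1}$. By Proposition \ref{map}, and since $\sigma+\alpha-1\ge\alpha$,
$$\|w^2\|_\infty\le\sum_{2^j>1/R}\|\nabla\Delta_jv\|_\infty\le CQ\sum_{2^j>1/R}2^{j(1-\sigma-\alpha)}\le CQR^{\sigma+\alpha-1}.$$
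Applying Lemma \ref{loc} to $w^2$ and adding the bound for $w^1$, we find
$$\|\D w\|_{L^p(B_R)}\le CR^{2/p}\big(QR^{\alpha-1}+N\big)=C\big(QR^{\alpha-\overline\alpha}+NR^{2/p}\big).$$
Now $[\D w]_\alpha\le2Q$. Averaging over $B_\rho$ with $\rho\le1$ gives
$$|h(z)-h(0)|=|\D w(0)|\le2Q\rho^\alpha+C\rho^{-2/p}\big(QR^{\alpha-\overline\alpha}+NR^{2/p}\big).$$
Choose $\rho$ with $2\rho^\alpha\le1/4$, and then $R$ with $C\rho^{-2/p}R^{\alpha-\overline\alpha}\le1/4$. This proves \eqref{goal}.
\end{proof}

\subsection{Interior estimate}
For $m\ge0$ let $r_m=\frac34-2^{-m-3}$. Fix cut-offs $0\le\eta_m\le1$ that equal $1$ on $B_{r_m}$, have support $\Sigma_m\subset B_{(r_m+r_{m+1})/2}$, and satisfy $\|\eta_m\|_{C^3}\le C8^m$. Note that $\eta_0=1$ on $B_{5/8}$.

\begin{prop}\label{int}
Let $v\in\Z^{\sigma+\alpha}$ and $h=\D v$. Suppose that $\|v\|_{C^\alpha}\le A_1$ and
$$\dd(h(x)-h(y))\le A_1(1+|h(y)|)|x-y|^\alpha\qquad\text{for }x,y\in B_{3/4}.$$
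Then $\|\eta_0v\|_{\Z^{\sigma+\alpha}}\le C$, where $C$ also depends on $A_1$.
\end{prop}

\begin{proof}
Let $v_m=\eta_mv$. Fix $m$, and put $g=\D v_{m+1}$ and $J=1+\|v_{m+1}\|_{\Z^{\sigma+\alpha/2}}$. By Proposition \ref{map}, $\|g\|_\infty\le CJ$. Since $h-g=\D((1-\eta_{m+1})v)$, estimate \eqref{tail} gives $\|h-g\|_{C^\alpha(\Sigma_m)}\le C^{m+1}$. Hence
$$\dd(g(x)-g(y))\le C^{m+1}J|x-y|^\alpha\qquad\text{for }x,y\in\Sigma_m.$$

The same bound, with a larger $C$, holds for $\eta_mg$ and all $x,y\in\R^2$. For $x,y\in\Sigma_m$ this follows from
$$(\eta_mg)(x)-(\eta_mg)(y)=\eta_m(x)\big(g(x)-g(y)\big)+\big(\eta_m(x)-\eta_m(y)\big)g(y).$$
If $y\notin\Sigma_m$, the left side equals $(\eta_m(x)-\eta_m(y))g(x)$. The case $x\notin\Sigma_m$ is symmetric.

As $v_m=\eta_mv_{m+1}$, we have $\D v_m=\eta_mg+E(\eta_m,v_{m+1})$. The last term has $C^\alpha$ norm at most $C^{m+1}J$, by Proposition \ref{comm}. So Proposition \ref{glob} applies to $v_m$ with $N=C^{m+1}J$. Together with \eqref{interp} it gives
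$$1+\|v_m\|_{\Z^{\sigma+\alpha}}\le C^{m+1}\big(1+\|v_{m+1}\|_{\Z^{\sigma+\alpha}}\big)^{1-\alpha/6}.$$
Let $\ell_m$ be the logarithm of the left side. Then $\ell_m\le C(m+1)+(1-\alpha/6)\ell_{m+1}$. Also $\ell_m=O(m+1)$, because $v\in\Z^{\sigma+\alpha}$. Iteration gives $\ell_0\le C\sum_{m\ge0}(m+1)(1-\alpha/6)^m$, which is the claim.
\end{proof}

\section{From viscosity solutions to classical solutions}

We approximate a viscosity solution by classical solutions of penalized equations in the whole plane.

\subsection{A global problem}
Consider operators $G:\HH\times\R^2\to\R$ with the following properties.
\begin{enumerate}
\item[(G1)] For all $h,h',x$ there is $\nu\in\mathcal N$ with $G(h,x)-G(h',x)=\int(h-h')\,d\nu$.
\item[(G2)] $|G(0,x)|\le A_2$ and $|G(h,x)-G(h,y)|\le A_2(1+|h|)|x-y|^\alpha$.
\item[(G3)] $G(h,x)=h_0$ for all $h$ when $x$ is outside some ball.
\end{enumerate}
Since $\mathcal N$ is convex and compact, (G1) is preserved under averaging of operators. If $h:\R^2\to\HH$ satisfies $G(h(x),x)=q(x)$, then (G1) and (G2) give
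\begin{equation}\label{incr}
\dd(h(x)-h(y))\le|q(x)-q(y)|+A_2(1+|h(y)|)|x-y|^\alpha.
\end{equation}

\begin{prop}\label{exist}
Let $G$ satisfy \textup{(G1)--(G3)}. Let $V$ be smooth, with $1\le V\le K$ and $V=K$ outside $B_1$. If $f\in C^\alpha(\R^2)$ has compact support, then
\begin{equation}\label{pen}
Vv-G(\D v,x)=f\qquad\text{in }\R^2
\end{equation}
has a solution $v\in\Z^{\sigma+\alpha}$ that vanishes at infinity.
\end{prop}

\begin{proof}
In this proof constants may depend on all the data. We use the embeddings $L^{\sigma,p}\subset W^{1,p}\subset C_0(\R^2)$ and $L^{\sigma+1,p}\subset\Z^{\sigma+\overline\alpha}$.

\emph{Step 1: $V\equiv K$ and $f\in L^p$.} The operator $L_0(K-L_0)^{-1}=K(K-L_0)^{-1}-1$ has norm at most $1$ on $L^2$. It has norm at most $2$ on $L^\infty$, since $K(K-L_0)^{-1}$ is convolution with a probability measure. So its norm on $L^p$ is at most $2^{\overline\alpha}\le1+\kappa$. In terms of $g=(K-L_0)v$, the equation reads
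$$g=f+\big(G(\D v,x)-L_0v\big).$$
By (G1), \eqref{near} and \eqref{contr}, the right side is a contraction in $g\in L^p$, with constant $1-\kappa^2$. We obtain a unique solution $v=\mathcal Rf\in L^{\sigma,p}$. The map $\mathcal R:L^p\to L^{\sigma,p}$ is Lipschitz, and
\begin{equation}\label{Rb}
\|\mathcal Rf\|_{L^{\sigma,p}}\le C\big(\|f\|_p+\|G(0,\cdot)\|_p\big),
\end{equation}
with $C$ independent of $G$.

\emph{Step 2: Lipschitz data.} Assume that (G2) holds with exponent $1$ and that $f$ is Lipschitz with compact support.

If $f_1\in W^{1,p}$, the translate of $\mathcal Rf_1$ by $z$ solves the equation of Step 1 with a right side that differs from $f_1$ by $O(|z|)$ in $L^p$. Here we use (G2), (G3) and $\D\mathcal Rf_1\in L^p$. Hence $\mathcal Rf_1\in L^{\sigma+1,p}$, and its equation holds at every point. Evaluating at an extremum of $\mathcal Rf_1-\mathcal Rf_2$ and using (G1), we get
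$$K\|\mathcal Rf_1-\mathcal Rf_2\|_\infty\le\|f_1-f_2\|_\infty\qquad\text{for }f_1,f_2\in W^{1,p}.$$

The map $\varphi\mapsto\mathcal R(f+(K-V)\varphi)$ is continuous on $C_0(\R^2)$, because $K-V$ has compact support. It has Lipschitz constant at most $1-1/K$ on the dense subset $C_c^\infty$, and so on all of $C_0(\R^2)$. Its fixed point $v$ solves \eqref{pen}. Since $v\in L^{\sigma,p}\subset W^{1,p}$, the previous paragraph shows that $v\in\Z^{\sigma+\overline\alpha}$.

\emph{Step 3: H\"older data.} Mollify $f$, and mollify $G$ in $x$, using nonnegative compactly supported kernels. Properties (G1)--(G3) hold uniformly, and Step 2 gives solutions $v_j$. At an extremum we see that $\|v_j\|_\infty\le\|f\|_\infty+A_2$. Then \eqref{Rb} bounds $v_j$ in $L^p$. By \eqref{incr} and Propositions \ref{map} and \ref{glob},
$$\|v_j\|_{\Z^{\sigma+\alpha}}\le C\big(1+\|v_j\|_{\Z^{\sigma+\alpha/2}}\big).$$
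So $v_j$ is bounded in $\Z^{\sigma+\alpha}$, by \eqref{interp}.

A subsequence converges locally uniformly to some $v\in\Z^{\sigma+\alpha}\cap L^p$, and such a function vanishes at infinity. Small and large $t$ contribute uniformly little to $\D v_j(x)$. Thus $\D v_j(x)\to\D v(x)$ in $\HH$ for each $x$, and $v$ solves \eqref{pen}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Dividing $u$ and the $c_{ab}$ by a constant, we may assume that $M+\|u\|_{C^\alpha}\le1$. Fix smooth cut-offs with values in $[0,1]$ such that
$$B_{3/4}\prec\chi_1\prec B_{4/5}\prec\chi_2\prec B_{7/8}\prec\chi_3\prec B_1,\qquad B_2\prec\chi_4\prec B_3.$$
Here $B\prec\chi\prec B'$ means that $\chi=1$ on $B$ and $\chi$ has compact support in $B'$.

\emph{Step 1: normalization.} Let $u_0=\chi_4u$, and let $T=\D((1-\chi_4)u)$ in $B_1$. By \eqref{tail}, $\|T\|_{C^\alpha(B_1)}\le C$. For $x\in B_1$, the function $t\mapsto F(h+T(x)-t,x)$ has difference quotients in $[-\Lambda,-\lambda]$, by \eqref{F1}. Let $G_0(h,x)$ be its zero. Then $G_0(h,x)$ has the sign of $F(h+T(x),x)$, and $|G_0(h,x)|\le C(1+|h|)$.

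If $t=G_0(h,x)$ and $t'=G_0(h',x)$, then \eqref{F1} gives $\int(h-h'-t+t')\,d\nu=0$ for some $\nu$ satisfying \eqref{ell}. Dividing by the mass of $\nu$ shows that $G_0$ satisfies (G1). By \eqref{F1} and \eqref{F2},
\begin{align*}
\lambda|G_0(h,y)-t|&\le|F(h+T(y)-t,y)-F(h+T(x)-t,x)|\\
&\le C(1+|h|)|x-y|^\alpha.
\end{align*}
Therefore $G(h,x)=\chi_3(x)G_0(h,x)+(1-\chi_3(x))h_0$ satisfies (G1)--(G3) with $A_2\le C$.

Let $\varphi$ be smooth and bounded. The definition of viscosity solution and the monotonicity of $F$ in $h$ show that
\begin{equation}\label{visc}
G(\D\varphi(x),x)\ge0\quad\text{if $u_0-\varphi$ has a global maximum at }x\in B_{7/8}.
\end{equation}
The opposite inequality holds at a global minimum.

\emph{Step 2: penalization.} For small $r>0$ put $V=1+r^{-\sigma}(1-\chi_1)$. Proposition \ref{exist} provides $v=v_r\in\Z^{\sigma+\alpha}$, vanishing at infinity, with
\begin{equation}\label{pen2}
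G(\D v,x)=V(v-u_0)\qquad\text{in }\R^2.
\end{equation}
Let $u_r$ be a standard mollification of $u_0$ at scale $r$. It satisfies $|\delta u_r(x,y)|\le C\min\{|y|^\alpha,r^{\alpha-2}|y|^2\}$, and
\begin{equation}\label{moll}
\|u_r-u_0\|_\infty\le Cr^\alpha,\qquad\|u_r\|_{C^\alpha}\le C,\qquad\|\D u_r\|_\infty\le Cr^{\alpha-\sigma}.
\end{equation}
We claim that
\begin{equation}\label{close}
\|v-u_0\|_\infty\le Cr^\alpha.
\end{equation}

Suppose that $m=\sup(u_0-v)>0$. We first show that $m$ is attained at some $x_0\notin B_{7/8}$. If not, let $v^j$ be mollifications of $v$. For large $j$, the function $u_0-v^j$ has a global maximum at some $x_j\in B_{7/8}$. A subsequence of $x_j$ tends to a maximum point $x_*$ of $u_0-v$. Since $\D v^j\to\D v$ uniformly, \eqref{visc} gives $G(\D v(x_*),x_*)\ge0$. But this number equals $-V(x_*)m<0$ by \eqref{pen2}, a contradiction.

Now consider $\Psi=u_r-v-m\chi_2$. It vanishes at infinity, $\Psi(x_0)\ge m-Cr^\alpha$, and $\Psi\le Cr^\alpha$ in $B_{4/5}$. If $\Psi$ has a global maximum at a point $x_1\notin B_{4/5}$, then $\D v(x_1)\ge\D(u_r-m\chi_2)(x_1)$. By \eqref{pen2}, (G1), (G2) and \eqref{moll},
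$$(1+r^{-\sigma})(u_0-v)(x_1)=-G(\D v(x_1),x_1)\le C(r^{\alpha-\sigma}+m).$$
In every case, then, $\sup\Psi\le C(r^\alpha+mr^\sigma)$. Comparing with $\Psi(x_0)$ gives $m\le Cr^\alpha$ for small $r$. The bound for $v-u_0$ is symmetric, and \eqref{close} follows.

\emph{Step 3: uniform estimates.} By \eqref{pen2} and \eqref{close},
$$\dd(\D v)\le|G(\D v,x)-G(0,x)|\le Cr^{\alpha-\sigma}.$$
With \eqref{moll} this gives $\dd(\D(v-u_r))\le Cr^{\alpha-\sigma}$, while $\|v-u_r\|_\infty\le Cr^\alpha$. Lemma \ref{loc} with $R=r$ shows that $[v-u_r]_\alpha\le C$. Hence $\|v\|_{C^\alpha}\le C$, independently of $r$.

In $B_{3/4}$ we have $V=1$, so the right side of \eqref{pen2} is bounded in $C^\alpha(B_{3/4})$. By \eqref{incr} and Proposition \ref{int},
$$\|\eta_0v_r\|_{\Z^{\sigma+\alpha}}\le C.$$
As $r\to0$, $v_r\to u_0$ uniformly. Therefore $\|\eta_0u\|_{\Z^{\sigma+\alpha}}\le C$, which is the estimate of the theorem. These bounds also give $\D v_r\to\D u_0$ uniformly in $B_{1/2}$. Thus $G(\D u_0,x)=0$ at every point of $B_{1/2}$, that is, $F(\D u(x),x)=0$. \qed

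\section{Singular solutions in higher dimensions}

Identify $\R^8$ with the traceless Hermitian $3\times3$ matrices, and $\R^5$ with the real ones among them, using the inner product $\tr(XY)$. In either space put
$$P(X)=\tr X^3,\qquad u(X)=|X|^{\beta-3}P(X),\qquad q(X)=|X|^{-2}P(X),$$
with $u(0)=q(0)=0$. Functions of this type are the standard singular solutions of second order equations \cite{NV1,NTV,NV2,Chu}. The device of testing in directions orthogonal to two given points comes from \cite{NV1}.

Define $\Phi(X)=|X|\,\D u(X/|X|)\in\HH$ and $\Phi(0)=0$. The function $u$ is $C^1$, smooth away from the origin, and homogeneous of degree $\beta<\sigma$. So we may differentiate under the integral, and $\Phi\in C^1(\R^n\setminus\{0\};\HH)$. By homogeneity,
\begin{equation}\label{hom}
\D u(X)=\Phi\big(|X|^{\beta-\sigma-1}X\big)\qquad\text{for }X\ne0.
\end{equation}

\begin{lem}\label{saddle}
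In both cases of Theorem \ref{sing} there is $c>0$ such that
\begin{equation}\label{sad}
\max_\theta\big(\Phi(X)-\Phi(Y)\big)(\theta)\ge c|X-Y|\qquad\text{for all }X,Y\in\R^n.
\end{equation}
\end{lem}

\begin{proof}
(a) If $X$ and $\Theta$ are orthogonal unit matrices, then
$$\delta u(X,t\Theta)=\big(2P(X)+6t^2\tr(X\Theta^2)\big)\psi(t)-2P(X),\qquad\psi(t)=(1+t^2)^{\frac{\beta-3}2}.$$
Hence, for every $X$ and every unit $\Theta\perp X$,
\begin{equation}\label{perp}
\Phi(X)(\Theta)=3c_1\tr(X\Theta^2)-c_0\,q(X),
\end{equation}
where
$$c_1=2(2-\sigma)\int_0^\infty t^2\psi\,\frac{dt}{t^{1+\sigma}},\qquad c_0=2(2-\sigma)\int_0^\infty(1-\psi)\frac{dt}{t^{1+\sigma}}.$$
Since $\psi<1<(1+t^2)\psi$ for $t>0$, we have $c_1>c_0>0$.

For $|X|=1$, the gradient of $q$ is the traceless matrix $3X^2-\mathrm{Id}-2P(X)X$. Each eigenvalue $s$ of $X$ satisfies the characteristic equation $P(X)=3s^3-\frac32s$. The corresponding eigenvalue of $\nabla q(X)$ is therefore
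$$6s^2-6s^4-1=\tfrac12-6\big(s^2-\tfrac12\big)^2\le\tfrac12.$$
So, away from the origin, $\frac12\mathrm{Id}-\nabla q$ is nonnegative and has trace $\frac32$.

Let $Z=X-Y$, and let $-\ell$ be its smallest eigenvalue, with unit eigenvector $e$. As $Z$ is traceless, $\ell\ge|Z|/\sqrt6$ and
$$\tr(Z\nabla q)=\tr\big(-Z(\tfrac12\mathrm{Id}-\nabla q)\big)\le\tfrac32\ell.$$
Integrating along the segment from $Y$ to $X$ gives $q(X)-q(Y)\le\frac32\ell$.

The matrices $\Theta\in\R^8$ with $\Theta e=0$ form a space of dimension three. Choose a unit one orthogonal to both $X$ and $Y$. Its eigenvalues are $0$ and $\pm1/\sqrt2$, so $\Theta^2=\frac12(\mathrm{Id}-ee^*)$ and $\tr(Z\Theta^2)=\ell/2$. By \eqref{perp},
$$\big(\Phi(X)-\Phi(Y)\big)(\Theta)\ge\tfrac32(c_1-c_0)\ell,$$
which proves \eqref{sad}.

(b) In $\R^5$, $P$ is a multiple of Cartan's isoparametric cubic. Nadirashvili and Vl\u adu\c t \cite{NV2} proved that $u=|X|^{-3/2}P$ is a viscosity solution of a uniformly elliptic equation $F_0(D^2u)=0$ in the unit ball. Put $W(X)=|X|D^2u(X/|X|)$ and $W(0)=0$. By uniform ellipticity and homogeneity, the largest eigenvalue of $W(X)-W(Y)$ is at least $c|W(X)-W(Y)|$ for all $X,Y$. We claim that
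\begin{equation}\label{bilip}
|X-Y|\le C|W(X)-W(Y)|.
\end{equation}

We have $\Delta P=0$ and $|\nabla P|^2=\frac32|X|^4$. Differentiating gives $D^2P\,\nabla P=3|X|^2X$ and $|D^2P|^2=21|X|^2$. For $|X|=1$,
$$W=D^2P-\tfrac32\big(\nabla P\otimes X+X\otimes\nabla P+P\,\mathrm{Id}\big)+\tfrac{21}4P\,X\otimes X.$$
Let $\Pi$ be the linear map $(\Pi W)_l=\sum_{i,j}W_{ij}\partial_{ijl}P$, and write $\hat X=X/|X|$. The identities above give, for $X\neq0$,
\begin{equation}\label{proj}
\tr W(X)=-\tfrac{45}4q(X),\qquad\Pi W(X)=12X+\tfrac{21}2q(X)\nabla P(\hat X).
\end{equation}
Euler's identity gives $|q(Y)|\le|Y|/\sqrt6$. The operator norm of $D^2P(X)$ is at most $\sqrt6|X|$, because $D^2P(X)[\Theta,\Theta]=2\langle X,\nabla P(\Theta)\rangle$. So for $0<|Y|\le|X|$,
$$|q(Y)|\,|\nabla P(\hat X)-\nabla P(\hat Y)|\le|Y|\,|\hat X-\hat Y|\le|X-Y|.$$
The second identity in \eqref{proj} now gives
$$|\Pi(W(X)-W(Y))|\ge\tfrac32|X-Y|-C|q(X)-q(Y)|.$$
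Together with the first identity, this proves \eqref{bilip}.

Thus \eqref{sad} holds for the map $\Phi_2(X)(\theta)=\langle W(X)\theta,\theta\rangle$. As $\sigma\to2$, $\D u$ and $\D\nabla u$ converge, uniformly near the unit sphere, to the second directional derivatives of $u$ and $\nabla u$. Hence the Lipschitz constant of the $1$-homogeneous map $\Phi-\Phi_2$ tends to zero, and \eqref{sad} holds for $\sigma$ near $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
Let $\mathcal K\subset\HH$ be the closure of the set of quotients $(\Phi(X)-\Phi(Y))/|X-Y|$. It lies in the closed convex hull of the compact set $\{\partial_e\Phi(X):|e|=|X|=1\}$, so it is compact. By Lemma \ref{saddle}, each $h\in\mathcal K$ is positive somewhere, and so has positive integral against some smooth, positive, even density. By compactness, there are finitely many such densities $k_1,\dots,k_m$ with $\max_j\int hk_j\,d\theta>0$ for all $h\in\mathcal K$. Define
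$$F(h)=\inf_{Y\in\R^n}\max_{1\le j\le m}\int\big(h-\Phi(Y)\big)k_j\,d\theta.$$
For $h=\Phi(X)$, the maximum is nonnegative for every $Y$ and vanishes at $Y=X$. Hence $F(\Phi(X))=0$ for all $X$. In particular $F(0)=0$, so $F$ is finite and defines an operator of the form \eqref{eq}.

By \eqref{hom}, $u$ solves $F(\D u)=0$ classically away from the origin. At the origin, $\nabla u=0$ and $u$ takes both signs at order $|X|^\beta$, with $\beta<2$. No $C^2$ function can touch $u$ there from either side. So $u$ is a viscosity solution in $\R^n$.
\end{proof}

\begin{rem}
Multiplying $u$ by a cut-off equal to $1$ on $B_2$ gives a bounded Lipschitz solution in $B_1$ of an equation with uniformly Lipschitz $c_{ab}$. So the exact statement of Theorem \ref{main} fails in these cases.
\end{rem}

\section{Applications}

Let $n=2$ again. In this section $\nu^x_{ab}=k_{ab}(x,\theta)\,d\theta$, where $k_{ab}$ is even in $\theta$ and $0<\lambda_0\le k_{ab}\le\Lambda_0$.

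\subsection{Rough exterior data}
For regular kernels, no global H\"older norm of $u$ is needed. As in \cite{Yu}, we move the increments of the tail onto the kernel.

\begin{cor}\label{bdd}
There is $\alpha_1=\alpha_1(\lambda_0,\Lambda_0)>0$ such that the following holds for $1\le\sigma<2$ and $0<\alpha<\alpha_1$. Suppose that $[k_{ab}]_{C^\alpha(B_1\times\Sp^1)}\le A$, $[c_{ab}]_{C^\alpha(B_1)}\le M$ and $|I(0,x)|\le M$. Then every viscosity solution of \eqref{eq} in $B_1$ satisfies
$$\|u\|_{\Z^{\sigma+\alpha}(B_{1/4})}\le C(M+U),\qquad U=\|u\|_{L^\infty(B_1)}+\int_{\R^2}\frac{|u(y)|}{(1+|y|)^{2+\sigma}}\,dy,$$
with $C$ depending only on $\lambda_0,\Lambda_0,\alpha,A$.
\end{cor}

\begin{proof}
Let $M^\pm$ be the extremal operators for even kernels between $\lambda_0(2-\sigma)|y|^{-2-\sigma}$ and $\Lambda_0(2-\sigma)|y|^{-2-\sigma}$. By \cite[Theorem 12.1]{CS1}, a bounded function $w$ with $M^+w\ge-N$ and $M^-w\le N$ in $B_1$ satisfies $\|w\|_{C^{\alpha_0}(B_{1/2})}\le C(\|w\|_\infty+N)$. For $\sigma\ge1$, the constants $\alpha_0$ and $C$ depend only on $\lambda_0,\Lambda_0$.

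The function $u\mathbf 1_{B_1}$ satisfies these inequalities in $B_{15/16}$ with $N=C(M+U)$. By scaling and covering, $\|u\|_{C^{\alpha_0}(B_{7/8})}\le C(M+U)$. Put $\alpha_1=\min\{\alpha_0,\,c_*\lambda_0/(2\Lambda_0)\}$.

Take a cut-off with $B_{3/4}\prec\eta\prec B_{7/8}$. Then $\|\eta u\|_{C^\alpha}\le C(M+U)$. The function $\eta u$ solves \eqref{eq} in $B_{1/2}$ once we add to $c_{ab}(x)$ the term
$$2(2-\sigma)\int(1-\eta(z))\,u(z)\,k_{ab}\Big(x,\frac{z-x}{|z-x|}\Big)\frac{dz}{|z-x|^{2+\sigma}}.$$
Only the kernel depends on $x$ here, and $|z-x|\ge1/4$. So this term has $C^\alpha(B_{1/2})$ norm at most $CU$. The claim follows from Theorem \ref{main}, rescaled to $B_{1/2}$.
\end{proof}

\subsection{A Liouville theorem}

\begin{cor}
Let $1<\sigma<2$. Suppose that $k_{ab}$ and $c_{ab}$ do not depend on $x$, that the $k_{ab}$ are uniformly H\"older continuous, and that $I(0)=0$. If $u$ is a viscosity solution of \eqref{eq} in $\R^2$ with $|u(x)|\le C(1+|x|)^\beta$ for some $0\le\beta<\sigma$, then $u$ is affine.
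\end{cor}

\begin{proof}
For $R\ge1$, the function $R^{-\beta}u(R\,\cdot)$ solves \eqref{eq} with $R^{\sigma-\beta}c_{ab}$ in place of $c_{ab}$. Corollary \ref{bdd} applies to it with $M=0$ and with $U$ bounded independently of $R$. Hence $[\nabla u]_{C^{\sigma-1}(B_{R/4})}\le CR^{\beta-\sigma}$. Letting $R\to\infty$ shows that $\nabla u$ is constant.
\end{proof}

By Theorem \ref{sing}, this statement is false in $\R^8$ for every $1<\beta<\sigma<2$.

\end{document}
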